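\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}

\begin{document}

\title{Bad reduction of random Belyi maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Belyi map of degree $d$ has good reduction at every prime $p>d$. We prove a converse for random Belyi maps: if $C\sqrt d\le p\le d$, then the probability of good reduction at $p$ is at most $\exp(-(1-3/\log p)\lfloor d/p\rfloor)$. In particular, almost every Belyi map has bad reduction at all primes between $C\sqrt d$ and $d/\log d$. The geometric part of the proof works for all $d$ and all odd $p$. It bounds the number of tame three-point covers in characteristic $p$ by the Perron eigenvector of an explicit graph, and it rests on the exactness of reduced differential forms at wild points of Berkovich curves. We then compute this eigenvector by a Bethe ansatz.
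\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
A cover of the $p$-adic projective line branched over $0,1,\infty$ either has good reduction or is residually wild over the Gauss point. It is an old problem to tell the two cases apart. By Grothendieck's specialization theorem \cite[XIII]{SGA1}, this amounts to describing the finite quotients of the tame fundamental group of $\PP^1\setminus\{0,1,\infty\}$ in characteristic $p$. The reduction is good when $p$ does not divide the order of the monodromy group $G$, see \cite{SGA1,Beckmann}, and hence when $p$ exceeds the degree $d$. Computations suggest that Belyi maps with $G\supseteq A_d$ and few bad primes are very rare, see \cite{Roberts}.

The existing methods treat covers that are only slightly wild. Raynaud \cite{Raynaud} and Wewers \cite{Wewers} describe the stable reduction when $p^2\nmid|G|$, which for $G=S_d$ means $d<2p$. Bouw and Osserman \cite{BO} use this to count certain covers of degree $p$ and genus zero in characteristic $p$. The lifting theorem of \cite{ABBR} concerns residually tame covers. Its extension by Brezner and Temkin \cite{BT} allows one wild point, of multiplicity $p$, in each fiber.

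In this paper we show that wild reduction is the rule for Belyi maps. We do not classify wild reductions or prove a lifting theorem for them. Instead, we use one of the restrictions found in \cite{BT}, in a form that holds in any degree, to bound the number of covers that are not wild.

\subsection{Methods and main results}

\subsubsection{Random Belyi maps}
Fix an embedding $\overline{\mathbf Q}\subset\overline{\mathbf Q}_p$ for each prime $p$. Choose $\sigma_0,\sigma_\infty\in S_d$ uniformly and independently, and consider the cover of $\PP^1_{\overline{\mathbf Q}}$, \'etale outside $\{0,1,\infty\}$, with this monodromy around $0$ and $\infty$. Let $q(d,p)$ be the probability that it has {\em good reduction} at $p$, that is, reduces to a tame cover of smooth curves. The cover is connected with probability $1-O(1/d)$, see \cite{Dixon}, so conditioning on connectedness changes our bounds only by a factor $1+O(1/d)$.

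\begin{theor}\label{main}
There is an absolute constant $C$ such that for every $d$ and every prime $p$ with $C\sqrt d\le p\le d$,
$$q(d,p)\le\exp\left(-\Big(1-\frac{3}{\log p}\Big)\Big\lfloor\frac dp\Big\rfloor\right).$$
\end{theor}

This is not explained by the ramification indices: the probability that $p$ divides one of them is $O((\log d)/p)$. We know of no earlier proof that $q(d,p)$ stays away from $1$ in this range. The range contains all but $O(\sqrt d)$ of the primes up to $d$.

\begin{cor}\label{maincor}
(i) With probability $1-O(1/\log^2d)$, a random Belyi map of degree $d$ has bad reduction at every prime $p$ with $C\sqrt d\le p\le d/\log d$.

(ii) The expected proportion of primes of good reduction among the primes $p\le d$ is at most $1+(e-1)\log(1-e^{-1})+o(1)$. In particular, it is less than $0.212$ for large $d$.

(iii) If $C\sqrt d\le p\le d$, the tame fundamental group of $\PP^1_{\overline{\mathbf F}_p}\setminus\{0,1,\infty\}$ has at most $d\cdot d!\,\exp(-(1-3/\log p)\lfloor d/p\rfloor)$ open subgroups of index $d$.
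\end{cor}

In characteristic zero the number of subgroups in (iii) is asymptotic to $d\cdot d!$.

\subsubsection{An inequality for tame covers}
Let $p$ be odd. A permutation or a partition is {\em $p$-regular} if none of its cycle lengths is divisible by $p$. Consider the graph on the $p$-regular elements of $S_d$ in which two elements are adjacent if they differ by a transposition. Let $T$ be its adjacency operator.

The graph is connected. Indeed, a cycle of length $m>1$ prime to $p$ splits into cycles of lengths $(1,m-1)$ or $(2,m-2)$, and one of these pairs consists of positive integers prime to $p$. So the largest eigenvalue $\theta$ of $T$ is simple and has a positive eigenvector $\chi$. We normalize it by $\chi(1)=1$ and extend it by zero to a class function on $S_d$. We write $\EE$ for the average over $S_d$.

Let $h(\mu,\nu,\lambda)$ be the weighted number of tame covers of $\PP^1_{\overline{\mathbf F}_p}$ of degree $d$ that have profiles $\mu,\nu,\lambda$ over $0,\infty,1$ and are \'etale elsewhere. Let $z_\mu$ be the order of the centralizer of a permutation of type $\mu$.

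\begin{theor}\label{ineq}
For every odd prime $p$, every $d\ge2$ and all $p$-regular partitions $\mu,\nu$ of $d$,
$$\sum_\lambda h(\mu,\nu,\lambda)\,\chi(\lambda)\le\frac{d!}{z_\mu z_\nu}\,\chi(\mu)\chi(\nu).$$
Consequently, $q(d,p)\le(\EE\sqrt\chi)^2\le\EE\chi$.
\end{theor}

If $p>d$ then $\chi=1$ and all these inequalities are equalities.

\subsubsection{A minimum principle}
In \cite[\S3.4]{BT}, the reduction of the trace form at a wild point of degree $p$ is shown to be exact, unless the different equals $|p|$. A Galois version is due to Henrio \cite{Henrio}. In equal characteristic the same phenomenon occurs in every degree for the form $df/f$. An exact form has no simple poles, and we deduce that a minimum of $\|df/f\|$ below $1$ on the skeleton must attract two zeros of $df/f$. Hence a cover whose branch points in $\mathbf G_m$ are simple and have distinct absolute values is residually tame.

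To prove Theorem~\ref{ineq}, we split the fiber over $1$ of a three-point cover into many simple branch points. We then count the resulting covers a second time, in a position where the minimum principle applies. Bounding the number of covers in characteristic $p$ from below by admissible covers is an idea we take from \cite{BO}.

\subsubsection{Bethe vectors}
Theorem~\ref{main} requires an upper bound on $\EE\chi$. We construct $\chi$ from a real solution of a system of $\lfloor d/p\rfloor$ algebraic equations and obtain a product formula for its normalization. The equations have the form of a degenerate limit of the Bethe equations for the intermediate long wave hierarchy \cite{Litvinov,FJM}. The eigenvector is modelled on the weight function of Schechtman and Varchenko \cite{SV}, and Lemma~\ref{annlem} uses Krichever's method of comparing poles \cite{Krichever}. We prove all the identities we need directly.

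\subsubsection{Small primes}
The condition $p\ge C\sqrt d$ is used only to solve the Bethe equations in real numbers. We expect $q(d,p)$ to decay exponentially in $d$ for each fixed odd $p$, but we do not prove this. For fixed $p$ we obtain exponential decay only for special passports, see Proposition~\ref{sparse}. We also prove no lower bound on $q(d,p)$.

\subsection{The structure of the paper}
Section~\ref{geomsec} contains the geometry and proves Theorem~\ref{ineq}. In Section~\ref{bethesec} we construct Bethe vectors and establish three identities for them. In Section~\ref{perronsec} we solve the Bethe equations, identify the solution with $\chi$, and prove Theorem~\ref{main} and Corollary~\ref{maincor}.

\subsubsection{Conventions}
Throughout, $p$ is odd, $k=\overline{\mathbf F}_p$, and $K$ is the completed algebraic closure of $k((t))$. A {\em cover} is a finite separable morphism $Y\to\PP^1$ with $Y$ smooth and projective, but possibly disconnected. It is {\em tame} if its ramification indices are prime to $p$. Covers are counted up to isomorphism with weight $1/|\mathrm{Aut}|$. A branch point is {\em simple} if its profile is $\tau=(2,1^{d-2})$.

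By \cite[XIII, 2.12]{SGA1}, reduction identifies Belyi covers with good reduction and tame three-point covers over $k$. Thus
\begin{equation}\label{qeq}
q(d,p)=\frac1{d!}\sum_{\mu,\nu,\lambda}h(\mu,\nu,\lambda).
\end{equation}

\section{Tame covers in characteristic $p$}\label{geomsec}

\subsection{Residually tame covers}

\subsubsection{Gluing}
A tame cover $f\colon Y\to\PP^1_K$ is {\em residually tame} if all extensions $\mathcal H(y)/\mathcal H(f(y))$ of completed residue fields of the Berkovich curves are tame.

Let $D\subset\PP^1(K)$ be a finite set with at least three points. The stable reduction of $(\PP^1,D)$ is a tree of lines, whose nodes and marked points we call special. We use the following form of the tame lifting theorem, see \cite[Theorem~B and \S\S6--7]{ABBR} and the earlier work \cite{Saidi}. Giving a residually tame cover \'etale outside $D$ is equivalent, compatibly with automorphisms, to giving:
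\begin{itemize}
\item[(1)] a tame cover of each line, \'etale outside its special points;
\item[(2)] for each node, an isomorphism between the two Kummer covers that these induce on the corresponding annulus.
\end{itemize}
A Kummer cover with profile $\lambda$ has $z_\lambda$ automorphisms. Suppose that each line $v$ has exactly three special points. Then the weighted number of residually tame covers with given profiles over $D$ is
\begin{equation}\label{glue}
\sum_{(\lambda_e)}\ \prod_{\text{nodes }e}z_{\lambda_e}\prod_{\text{lines }v}h(\text{profiles at the special points of }v),
\end{equation}
where the $\lambda_e$ run over $p$-regular partitions of $d$.

\subsubsection{One simple branch point}
\begin{lem}\label{elem}
Let $\mu,\mu'$ be $p$-regular and let $\sigma$ have type $\mu$. Then $z_\mu h(\mu,\mu',\tau)$ is the number of transpositions $t$ such that $\sigma t$ has type $\mu'$.
\end{lem}
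\begin{proof}
Over $\mathbf C$ this is Riemann's existence theorem, so it suffices to list the covers in a way that does not depend on the characteristic. Components unramified over $1$ are given by $x\mapsto x^m$. By the Riemann--Hurwitz formula, the remaining component has genus zero and three points over $\{0,\infty\}$. Up to exchanging $0$ and $\infty$, it is given by $cx^a(x-1)^b$. If $a$, $b$ and $a+b$ are invertible, this function has exactly one critical point outside $\{0,1,\infty\}$, namely $a/(a+b)$. This point is simple, and the condition that it lies over $1$ determines $c$. The automorphism groups are also the same as over $\mathbf C$.
\end{proof}

\subsection{The minimum principle}

\subsubsection{Exactness}
Let $\|\ \|$ be the K\"ahler seminorm on differential forms on a smooth $K$-curve $Y$, see \cite[\S\S3.2--3.3]{BT}. On the skeleton of an annulus with coordinate $t$ one has $\|u\,dt/t\|=|u|$. At a point $y$ of type 2, a non-zero form $\omega$ has a scaled reduction $\widetilde\omega$, which is a meromorphic form on the residue curve $C_y$. The slope of $\log\|\omega\|$ in the direction of $v\in C_y$ is $-\ord_v\widetilde\omega-1$. If the direction $v$ is an open disc containing no poles of $\omega$, then $\ord_v\widetilde\omega$ is the number of zeros of $\omega$ in that disc.

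\begin{lem}\label{exact}
Let $Y$ be connected, let $f\in K(Y)$ satisfy $df\ne0$, and put $\omega=df/f$. Let $y$ be a point of type 2. Then $\|\omega\|_y\le1$, and if $\|\omega\|_y<1$ then $\widetilde\omega$ is exact.
\end{lem}
\begin{proof}
Scale $f$ so that $|f|_y=1$. Choose $t\in K(Y)$ with $|t|_y=1$ and $\widetilde t\notin k(C_y)^p$. Then $\|dt\|_y=1$, and $1,t,\dots,t^{p-1}$ is an orthonormal basis of $K(Y)$ over $K(Y)^p$. Write $f=\sum_ia_i^pt^i$. Then $\|\omega\|_y=\max_{i\ge1}|a_i|_y^p\le1$.

If this maximum is $|c|<1$ with $c\in K$, then $|a_0|_y=1$ and $f=a_0^p(1+cu)$ with $|u|_y=1$. Hence $\omega/c=du/(1+cu)$ reduces to $d\widetilde u$.
\end{proof}

\subsubsection{Separated branch points}
\begin{prop}\label{minprin}
Let $f\colon Y\to\PP^1_K$ be a tame cover. Assume that its branch points in $K^\times$ are simple and have pairwise distinct absolute values. Then $f$ is residually tame.
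\end{prop}
\begin{proof}
We may assume that $Y$ is connected. The form $\omega=df/f$ has simple poles along $P=f^{-1}\{0,\infty\}$, with residues in $\mathbf F_p^\times$. It has simple zeros at the other ramification points, and no other zeros or poles. If $Y=\PP^1$ and $|P|=2$, then $f$ is a Kummer cover and we are done.

Otherwise let $\Gamma$ be the skeleton of the stable model of $(Y,P)$, with its legs. Add to its vertices the points to which the zeros of $\omega$ retract. Then $\|\omega\|$ is monomial on each edge and equals $1$ on each leg. Every vertex $y$ satisfies $\val(y)\ge1$, and either $2g(y)-2+\val(y)\ge1$ or $(g(y),\val(y))=(0,2)$. In both cases
\begin{equation}\label{two}
2g(y)-2+2\val(y)\ge2.
\end{equation}
Let $n(y)$ be the number of zeros of $\omega$ that retract to $y$. The function $|f|$ is constant on the discs retracting to $y$, so the hypothesis gives $n(y)\le1$.

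Suppose that the minimum of $\|\omega\|$ on $\Gamma$ is less than $1$, and let $y$ be a vertex where it is attained. All slopes of $\|\omega\|$ along $\Gamma$ at $y$ are non-negative, so $\widetilde\omega$ has a pole in each of the $\val(y)$ directions of $\Gamma$. By Lemma~\ref{exact} the form $\widetilde\omega$ is exact, so these poles have order at least $2$. Computing the degree of $\widetilde\omega$ gives $2g(y)-2\le n(y)-2\val(y)$. Together with \eqref{two} this contradicts $n(y)\le1$.

Thus $\|\omega\|=1$ on $\Gamma$. At each vertex the scaled reduction $\widetilde f$ then satisfies $d\widetilde f/\widetilde f=\widetilde\omega\neq0$, so $\widetilde f$ is separable. The form $\widetilde\omega$ has simple poles in the directions of $\Gamma$. Hence the orders of $\widetilde f$ there, which are the degrees of $f$ on the adjacent annuli and punctured discs, are prime to $p$. At any other point of $C_y$ we have $\ord_v\widetilde\omega\le1$, so $f$ has degree at most $2$ on the corresponding disc. Therefore $f$ is residually tame at all points.
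\end{proof}

\subsection{Counting in two ways}

\subsubsection{The basic inequality}
Write $\sigma\in\mu$ if $\sigma$ has type $\mu$, and fix an element $\sigma_\lambda\in\lambda$ for each $\lambda$.

\begin{prop}\label{basic}
For all $b\ge0$ and all $p$-regular $\mu,\nu$,
$$\sum_\lambda h(\mu,\nu,\lambda)\,T^b(\sigma_\lambda,1)\le\frac1{d!}\sum_{\sigma\in\mu,\ \sigma'\in\nu}T^b(\sigma,\sigma').$$
\end{prop}
\begin{proof}
For $b=0$ both sides equal $\delta_{\mu\nu}/z_\mu$, so let $b\ge1$. Let $v_1,\dots,v_b\in K$ be algebraically independent over $\mathbf F_p$. Let $H$ be the weighted number of covers with profiles $\mu,\nu$ over $0,\infty$, simply branched over the $v_i$, and \'etale elsewhere. Any two such tuples are conjugate under an automorphism of the abstract field $K$, so $H$ does not depend on the tuple.

First choose $|v_1|<\dots<|v_b|$. By Proposition~\ref{minprin}, all the covers are residually tame. The stable reduction of $(\PP^1,\{0,\infty,v_1,\dots,v_b\})$ is a chain of $b$ lines with three special points each. By \eqref{glue} and Lemma~\ref{elem}, $H$ equals the right-hand side.

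Next choose $1>|v_1-1|>\dots>|v_b-1|$, and mark also the point $1$, with profile $1^d$. The stable reduction now consists of a line carrying $0$ and $\infty$, followed by a chain of $b$ lines that ends with the point $1$. By \eqref{glue} and Lemma~\ref{elem}, the weighted number of residually tame covers equals the left-hand side. It is at most $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ineq}]
By linearity, Proposition~\ref{basic} remains true when $T^b$ is replaced by $(1+T)^b/(1+\theta)^b$. The spectrum of $T$ lies in $[-\theta,\theta]$. So as $b\to\infty$ this matrix tends to the matrix with entries $\chi(\sigma)\chi(\sigma')/\sum_{\sigma''}\chi(\sigma'')^2$. This gives the first inequality.

Divide it by $\sqrt{\chi(\mu)\chi(\nu)}$ and sum over $\mu$ and $\nu$:
$$\sum_{\mu,\nu,\lambda}h(\mu,\nu,\lambda)\frac{\chi(\lambda)}{\sqrt{\chi(\mu)\chi(\nu)}}\le d!\,(\EE\sqrt\chi)^2.$$
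The function $h$ is symmetric in its three arguments. So we may replace the fraction by the average of its three cyclic permutations. Their product is $1$, hence their average is at least $1$. Now apply \eqref{qeq}.
\end{proof}

\subsubsection{A fixed prime}
The next result is not needed for Theorem~\ref{main}.

\begin{prop}\label{sparse}
Let $p$ be any odd prime and let $b\le d/(10p)$. Among the Belyi covers of degree $d$ with profile $\lambda=(2^b,1^{d-2b})$ over $1$, the weighted proportion with good reduction at $p$ is at most $e^{-b/(2p)}$.
\end{prop}
\begin{proof}
Put $\beta=\sqrt{1-2/p}$. Consider a cycle of length $m$ prime to $p$. The number of transpositions that split it into two cycles of length prime to $p$ is $\frac m2(m-1-2\lfloor m/p\rfloor)$, which is at most $\beta^2(\binom m2+m)$. Hence the function $u(\sigma)=\beta^{-\#\text{cycles}(\sigma)}$ satisfies $Tu\le\beta\binom{d+1}2u$, and so $\theta\le\beta\binom{d+1}2$.

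In Proposition~\ref{basic} keep only the term $\lambda$, for which $T^b(\sigma_\lambda,1)=b!$, and sum over $\mu,\nu$. We get $b!\sum_{\mu,\nu}h(\mu,\nu,\lambda)\le\theta^b$. In characteristic zero the left-hand side equals $\prod_{j=0}^{b-1}\binom{d-2j}2$. So the proportion is at most
$$\beta^b\Big(\frac{d+1}{d-2b+1}\Big)^{2b}\le\exp\Big(-\frac bp+\frac{4b^2}{d-2b}\Big)\le e^{-b/(2p)}.\qedhere$$
\end{proof}

\section{Bethe vectors}\label{bethesec}
From now on $d=wp+r$, with $w\ge1$ and $0\le r<p$.

\subsection{Class functions as wedges}

\subsubsection{Operators}
We identify class functions on symmetric groups with symmetric functions, so that the Schur function $s_\lambda$ is the irreducible character, see \cite[Chapter~I]{Macdonald}. Let $\alpha_{-m}$ be multiplication by the $m$-th power sum, and let $\alpha_m$ be its adjoint.

The operator $\mathcal N=\sum_{n\ge1}\alpha_{-pn}\alpha_{pn}$ multiplies the value of a class function at $\sigma$ by the total length of the cycles of $\sigma$ whose length is divisible by $p$. A class function is supported on $p$-regular elements if and only if it is killed by all $\alpha_{pn}$ with $n\geq1$. The image of $\alpha_{-pn}$ vanishes on $p$-regular elements.

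Define $T_0$ by $(T_0u)(\sigma)=\sum_tu(\sigma t)$, where $t$ runs over all transpositions. It multiplies $s_\lambda$ by the sum of the contents of $\lambda$. The operator $T$ is the compression of $T_0$ to the functions supported on $p$-regular elements.

\subsubsection{Wedges}
Let $V$ have basis $e_x$ for $x\in\frac1p\mathbf Z$, and let $Ue_x=e_{x+1}$. Fix $N\ge d+p$. For $|\lambda|\le d$ we identify
$$s_\lambda=e_{x_1}\wedge\dots\wedge e_{x_N},\qquad x_j=(\lambda_j-j)/p.$$
For an operator $B$ on $V$, let $\delta(B)$ be the induced derivation of $\bigwedge^NV$. In degrees at most $d$, the Murnaghan--Nakayama rule says that
$$\alpha_{-pn}=\delta(U^n),\qquad\alpha_{pn}=\pi\delta(U^{-n}),$$
where $\pi$ kills the wedges that contain some $e_x$ with $x<-N/p$. Replacing a factor $e_x$ by $e_{x+1}$ increases the sum of the contents by $p^2x+p(p+1)/2$.

Let $\kappa=s_{(r)}$ and $a_0=(r-1)/p$. As $N\to\infty$, the positions $x_j$ of $\kappa$ fill the $p$ progressions $a,a-1,a-2,\dots$, where $a$ runs over the roots of the polynomial
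$$A(z)=\frac{z-a_0}{z-a_0+1}\prod_{j=2}^{p+1}\Big(z+\frac jp\Big).$$

\subsection{The construction}
Let $z_1,\dots,z_w$ be generic complex numbers. We use coefficients in $\mathbf C[\eta_1,\dots,\eta_w]/(\eta_1^2,\dots,\eta_w^2)$. For a sequence $I=(i_1,\dots,i_m)$ of distinct indices put
$$\eta_I=\eta_{i_1}\cdots\eta_{i_m},\qquad D_I=\prod_{l=1}^{m-1}\frac1{z_{i_{l+1}}-z_{i_l}-1}.$$
Define
$$g_0=1,\qquad g_m(x)=\sum_{|I|=m}\frac{\eta_ID_I}{z_{i_1}-x},\qquad Ge_x=\sum_{m\ge0}g_m(x)e_{x+m}.$$
Expand $\widehat G=\bigwedge^NG$ as $\sum_J\eta_J\Psi_J$, where $J$ runs over the subsets of $\{1,\dots,w\}$. The operator $\Psi_J$ raises the degree by $p|J|$ and depends only on the $z_i$ with $i\in J$. The {\em Bethe vector} is
$$\Psi=\Psi_{\{1,\dots,w\}}\kappa.$$
It is a class function on $S_d$ and does not depend on $N$.

For a non-empty subset $J$ let $c(J)=\sum_ID_I$, summed over the orderings $I$ of $J$, and let $J^c$ be the complement of $J$. Finally, put
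$$\varphi(z)=\frac1{z-1}+\frac1{z+1}-\frac2z,\qquad B_i=\frac{A'(z_i)}{A(z_i)}+\sum_{j\ne i}\varphi(z_i-z_j).$$
The statements below are identities of rational functions of $z$. They therefore hold whenever no $z_i$ is a position of $\kappa$ and no difference $z_i-z_j$, $i\ne j$, lies in $\{0,\pm1\}$.

\subsection{Three identities}

\subsubsection{The action of $T_0$}
\begin{lem}\label{tlem}
Put $\theta(z)=\binom d2-p^2\sum_{i=1}^w(a_0+i-1-z_i)$. Then
$$T_0\Psi=\theta(z)\Psi-p^2\sum_{J\ne\emptyset}|J|\,c(J)\,\alpha_{-p|J|}\Psi_{J^c}\kappa.$$
\end{lem}
\begin{proof}
Let $Qe_x=\frac12x(x-1)e_x$, and let $Z$ be the derivation of the coefficient ring with $Z\eta_i=z_i\eta_i$. For a sequence $I$ of length $m$ we have
$$\sum_{l=1}^mz_{i_l}-\sum_{l=0}^{m-1}(x+l)=m(z_{i_1}-x)+\sum_{l=1}^{m-1}(m-l)(z_{i_{l+1}}-z_{i_l}-1).$$
Each summand on the right cancels one denominator of $D_I/(z_{i_1}-x)$. It cuts $I$ into an initial and a final segment, and its coefficient is the length of the final segment. Hence
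$$Z(G)-[Q,G]=\sum_{J\ne\emptyset}|J|\,c(J)\,\eta_JU^{|J|}G.$$
Pass to $\bigwedge^N$, apply the result to $\kappa$, and take the coefficient of $\eta_1\cdots\eta_w$.

It remains to compare $\delta(Q)$ with $T_0$. The operator $T_0-p^2\delta(Q)$ is a scalar on the span of the wedges obtained from $\kappa$ by $w$ unit moves. We find this scalar from $s_{(d)}$, which is obtained by moving $e_{a_0}$ to $e_{a_0+w}$ and satisfies $T_0s_{(d)}=\binom d2s_{(d)}$. This gives the stated value of $\theta(z)$.
\end{proof}

\subsubsection{The action of $\alpha_{pn}$}
\begin{lem}\label{annlem}
For every $n\ge1$,
$$\alpha_{pn}\Psi=\sum_{|J|=n}c(J)\Big(\sum_{i\in J}B_i\Big)\Psi_{J^c}\kappa.$$
\end{lem}
\begin{proof}
Step 1. {\it Auxiliary functions.} Put $g=\sum_mg_m$ and $f_0=1$. For $1\le m\le n$ put
$$f_m(x)=n\sum_{|I|=m}\frac{\eta_ID_I}{(z_{i_1}-x)(z_{i_m}+n-m+1-x)}.$$
In these functions, every term with a pole in $z_i+\mathbf Z$ contains $\eta_i$. So multiplication by $\eta_i$ removes all poles in $z_i+\mathbf Z$, and products of translates of these functions have only simple poles. The definitions give all the residues:
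\begin{gather*}
\Res_{z_i}g=-\eta_ig(z_i+1),\qquad\Res_{z_i}f_m=-\eta_if_{m-1}(z_i+1),\\
\Res_{z_i+n-m+1}f_m=\eta_if_{m-1}(z_i+n-m+1).
\end{gather*}
Since $f_n(\infty)=0$, it follows that
\begin{equation}\label{fn}
f_n(x)=\sum_i\beta_i\Big(\frac1{z_i-x}-\frac1{z_i+1-x}\Big),\qquad\beta_i=\eta_if_{n-1}(z_i+1).
\end{equation}

We claim that $\beta_i=\sum_{J\ni i,\,|J|=n}c(J)\eta_J$. This is clear for $n=1$. For $n>1$, the coefficient of $\eta_J$ in $\beta_i$ is $-n$ times the sum, over the cyclic orderings $(j_l)$ of $J$, of $\prod_l(z_{j_{l+1}}-z_{j_l}-1)^{-1}$. The $n$ denominators around a cycle add up to $-n$. So the factor $-n$ can be replaced by the sum over the $n$ ways of cutting the cycle open, and this gives $c(J)$.

Let $\mathcal D$ be the derivation of the coefficient ring given by
$$\mathcal D\eta_j=\gamma_j\eta_j,\qquad\gamma_j=\sum_{i\ne j}\beta_i\varphi(z_i-z_j).$$
By \eqref{fn}, $\eta_j\gamma_j=\eta_j(f_n(z_j+1)-f_n(z_j))$.

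Step 2. {\it An identity in one variable.} We claim that
$$E(x):=g(x)-\mathcal Dg(x)-\sum_{m=0}^nf_m(x)g(x-n+m)$$
is zero. It vanishes at infinity, and its poles lie among the points $z_i+l$ with $0\le l\le n$.

At $z_i+l$ with $l\ge1$, only the summands $m=n-l$ and $m=n-l+1$ have poles. Their residues are $\mp\eta_if_{n-l}(z_i+l)g(z_i+1)$, so they cancel. At $z_i$ we obtain
\begin{align*}
\Res_{z_i}E={}&-\eta_i\,(g-\mathcal Dg-\gamma_ig)(z_i+1)+\eta_if_n(z_i)g(z_i+1)\\
&+\eta_i\sum_{m=0}^{n-1}f_m(z_i+1)g(z_i+1-n+m).
\end{align*}
By the formula for $\eta_i\gamma_i$, this equals $-\eta_iE(z_i+1)$. Therefore $E(x)=\sum_i\eta_iE(z_i+1)/(z_i-x)$. Comparing the terms of lowest degree in $\eta$ gives $E=0$.

Step 3. {\it Passing to wedges.} Define $Oe_x=\sum_{m=0}^nf_m(x)e_{x-n+m}$. Separating the identity $E=0$ by degree in $\eta$ gives $U^{-n}G=GO+\mathcal D(G)$. Hence
$$\alpha_{pn}\widehat G\kappa=\pi\widehat G\,\delta(O)\kappa+\mathcal D(\widehat G\kappa).$$
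We let $N\to\infty$, noting that the first and the last terms do not depend on $N$.

The summands of $O$ with $m<n$ move a factor of $\kappa$ down. This gives zero unless the factor lands at a position $x<-N/p$. To survive $\pi$, such a factor must be moved up again by $G$, which contributes $1/(z_i-x)=O(1/N)$. The other coefficients are bounded. The number of non-zero terms is also bounded, because only factors within distance $w$ of a vacant position can be moved up. So these summands contribute $O(1/N)$.

The summand $m=n$ multiplies $\kappa$ by $\sum_jf_n(x_j)$. By \eqref{fn} this sum telescopes along each of the $p$ progressions and tends to $\sum_i\beta_iA'(z_i)/A(z_i)$.

Taking the coefficient of $\eta_1\cdots\eta_w$, we obtain
$$\alpha_{pn}\Psi=\sum_{|J|=n}c(J)\sum_{i\in J}\Big(\frac{A'(z_i)}{A(z_i)}+\sum_{j\notin J}\varphi(z_i-z_j)\Big)\Psi_{J^c}\kappa.$$
Since $\varphi$ is odd, the terms with $j\in J\setminus\{i\}$ can be added without changing the sum.
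\end{proof}

\subsubsection{The mean and the value at the identity}
\begin{lem}\label{vallem}
With $I$ running over the orderings of $\{1,\dots,w\}$,
$$\EE\Psi=\sum_I\frac{D_I}{z_{i_1}-a_0},\qquad\Psi(1)=\frac{d!}{r!}\prod_{i=1}^w\frac1{p^pA(z_i)}\prod_{i<j}\frac{(z_i-z_j)^2}{(z_i-z_j)^2-1}.$$
\end{lem}
\begin{proof}
The mean is the coefficient of $s_{(d)}$. Since $G$ only moves factors up, $s_{(d)}$ arises from $\kappa$ only by moving $e_{a_0}$ to $e_{a_0+w}$. This proves the first formula.

Let $\ell$ be the linear functional with $\ell(s_\lambda)=s_\lambda(1)/|\lambda|!$, where $s_\lambda(1)$ is the dimension of the representation. By the Frobenius dimension formula,
$$\ell(e_{x_1}\wedge\dots\wedge e_{x_N})=\frac{\prod_{i<j}(l_i-l_j)}{\prod_il_i!},\qquad l_i=px_i+N.$$
For a basis wedge $\xi$ of degree at most $d$, with set of positions $X$, put
$$R_\xi(z)=\prod_{x\in X}\frac{z+1-x}{z-x}\prod_{m=1}^p\frac1{pz+N+m}.$$
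The lowest $p$ positions are occupied, so the poles of the second product cancel. In particular, $R_\kappa=1/(p^pA)$.

For $x\in X$, let $\xi^x$ be obtained from $\xi$ by replacing $e_x$ with $e_{x+1}$. Then $\Res_xR_\xi=\ell(\xi^x)/\ell(\xi)$. If $\xi^x\ne0$, then also
$$R_{\xi^x}(z)=R_\xi(z)\frac{(z-x)^2}{(z-x)^2-1}.$$
We prove by induction on $|J|$ that, whenever $\deg\xi+p|J|\le d$,
$$\ell(\Psi_J\xi)=\ell(\xi)\prod_{i\in J}R_\xi(z_i)\prod_{i<j\text{ in }J}\frac{(z_i-z_j)^2}{(z_i-z_j)^2-1}.$$

The case $J=\emptyset$ is trivial. Otherwise replace every $z_i$ by $z_i+t$. Both sides become rational functions of $t$ that vanish at infinity. Their poles are simple and occur where $z_i+t=x$ with $i\in J$ and $x\in X$. By the definition of $G$, the residue of $\Psi_J\xi$ at such a point is $\Psi_{J\setminus\{i\}}\xi^x$. By induction and the two properties of $R_\xi$, the residues of the two sides agree. Hence the two sides are equal. It remains to take $\xi=\kappa$, for which $\ell(\kappa)=1/r!$.
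\end{proof}

\begin{cor}\label{onshell}
Assume that $B_1=\dots=B_w=-s$.

(i) If $s>0$, then $(T_0-p^2s^{-1}\mathcal N)\Psi=\theta(z)\Psi$.

(ii) If $s=0$, then $\Psi$ is supported on $p$-regular elements and $T\Psi=\theta(z)\Psi$.
\end{cor}
\begin{proof}
By Lemma~\ref{annlem}, $\alpha_{pn}\Psi=-sn\sum_{|J|=n}c(J)\Psi_{J^c}\kappa$. Now apply Lemma~\ref{tlem}.
\end{proof}

\section{The Perron vector}\label{perronsec}
In this section $C\sqrt d\le p\le d$, where $C$ is a sufficiently large absolute constant. Thus $p\ge C^2$ and $w\le p/C^2$. All implied constants are absolute and do not depend on $C$.

\subsection{Real coordinates}

\subsubsection{The product formula}
Introduce variables $\varepsilon_1,\dots,\varepsilon_w$ and put
$$\Delta_i=\varepsilon_1+\dots+\varepsilon_i,\qquad u_i=i-1-\Delta_i\quad(0\le i\le w),\qquad z_i=a_0+u_i.$$
Thus $u_0=-1$ and $u_i-u_{i-1}-1=-\varepsilon_i$. For $r<m\le d$ put $i(m)=\lceil(m-r)/p\rceil$ and $t_m=p\Delta_{i(m)}/m$. The definition of $A$ gives
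$$p^pA(z_i)=\frac{u_i}{u_i+1}\prod_{i(m)=i}m(1-t_m).$$
So Lemma~\ref{vallem} becomes
\begin{equation}\label{prod}
\Psi(1)=\frac{(-1)^w}{\varepsilon_1\cdots\varepsilon_w}\,e^{M+L},
\end{equation}
where
$$M=-\sum_{m=r+1}^d\log(1-t_m),\qquad L=\sum_{0\le i<j\le w}L_{ij}(u_j-u_i).$$
Here $e^{L_{ij}(u)}$ is $u/(u-1)$ for $i=0$ and $u^2/(u^2-1)$ for $i\ge1$, except that the factor $u-1$ is omitted from the denominator when $j=i+1$.

\subsubsection{The box}
For $1\le l\le w$ put
$$F_l=\sum_{i(m)\ge l}\frac pm,\qquad\rho_l=\frac2{F_l},$$
and let $\mathcal B$ be the box $0\le\varepsilon_l\le\rho_l$. Since $d<2wp$, we have $F_l\ge p(w-l+1)/(2w)$. Hence
\begin{equation}\label{rho}
\rho_1\le\dots\le\rho_w\le\frac4{C^2},\qquad\sum_l\rho_l\le\frac{4w(1+\log p)}p.
\end{equation}
We write $\partial_l=\partial/\partial\varepsilon_l$.

\begin{lem}\label{estlem}
On $\mathcal B$ the following hold.

(i) $0\le t_m\le2/\log p$.

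(ii) $M$ is convex, $\partial_lM\ge F_l$, and $M\ge(1-2/\log p)\sum_l\varepsilon_l\partial_lM$.

(iii) $L(0)=0$, $\partial_lL=O(1)$, and the Hessian of $L$ has norm $O(1)$.
\end{lem}
\begin{proof}
(i) We have $F_1\ge p\log(1+\frac p{r+1})$, and the function $x\log(1+p/x)$ is increasing. So for $i(m)=1$ we get $t_m\le p\rho_1/(r+1)\le2/\log(1+p)$. For $i=i(m)\ge2$ we have $m\ge ip/2$. Then \eqref{rho} gives
$$t_m\le\frac{2\Delta_i}i\le\frac2w\sum_l\rho_l\le\frac{8(1+\log p)}p\le\frac2{\log p}.$$

(ii) The $t_m$ are linear forms in $\varepsilon$, so $M$ is convex. Moreover,
$$\partial_lM=\sum_{i(m)\ge l}\frac p{m(1-t_m)},\qquad\sum_l\varepsilon_l\partial_lM=\sum_m\frac{t_m}{1-t_m}.$$
Now use (i) and $-\log(1-t)\ge t$.

(iii) At $\varepsilon=0$ the pairs with $i=0$ contribute $\prod_{j=2}^w\frac j{j-1}$ to $e^L$. For fixed $j\ge2$ the pairs with $i\ge1$ contribute $\frac12\prod_{n=2}^{j-1}\frac{n^2}{n^2-1}=\frac{j-1}j$. So $L(0)=0$.

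Put $n=j-i$. By \eqref{rho}, $u_j-u_i\in[\frac34n,n]$, and this difference depends only on the $n$ variables $\varepsilon_{i+1},\dots,\varepsilon_j$. On this interval, $L_{ij}'=O(n^{-3})$ and $L_{ij}''=O(n^{-4})$ if $i\ge1$, while $L_{0j}'=O(n^{-2})$ and $L_{0j}''=O(n^{-3})$. For each $n$, a given $\varepsilon_l$ occurs in at most $n$ pairs with $i\ge1$ and in at most one pair with $i=0$. So $\partial_lL$ and the absolute row sums of the Hessian are $O(\sum_nn^{-2})$.
\end{proof}

\subsection{Solving the Bethe equations}

\begin{prop}\label{solution}
There is an interior point $\varepsilon$ of $\mathcal B$ at which
$$\varepsilon_l\,\partial_l(M+L)=1\quad(1\le l\le w)\qquad\text{and}\qquad\Psi=\Psi(1)\chi.$$
\end{prop}
\begin{proof}
Step 1. {\it A family of solutions.} For $s\ge0$ consider the function
$$\Phi_s=\sum_l\log\varepsilon_l-M-L-s\sum_l(w-l+1)\varepsilon_l$$
on the part of $\mathcal B$ where all $\varepsilon_l$ are positive. By \eqref{rho} and Lemma~\ref{estlem}, it is strictly concave. It tends to $-\infty$ when some $\varepsilon_l\to0$. On the face $\varepsilon_l=\rho_l$ we have $\partial_l\Phi_s\le-F_l/2+O(1)<0$, because $F_l\ge C^2/2$.

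Hence $\Phi_s$ has a unique maximum $\varepsilon(s)$. It is an interior point and depends continuously on $s\in[0,\infty)$. It satisfies
\begin{equation}\label{crit}
1/\varepsilon_l=\partial_l(M+L)+s(w-l+1).
\end{equation}
In particular, $\varepsilon(s)\to0$ as $s\to\infty$.

At interior points of $\mathcal B$ we have $-2/p<z_1<a_0<z_2<\dots<z_w$, where the first inequality follows from $t_{r+1}<1$. Also, no difference of two distinct roots lies in $\{0,\pm1\}$. So the results of Section~\ref{bethesec} apply, and $\Psi\ne0$ by \eqref{prod}.

By Lemma~\ref{vallem}, $B_i=-\partial\log|\Psi(1)|/\partial z_i$. Together with \eqref{prod} this gives $\partial_l\Phi_s=-\sum_{i\ge l}(B_i+s)$. So at $\varepsilon(s)$ all the $B_i$ equal $-s$.

Step 2. {\it The eigenvalue is the largest one.} Let $\theta_s=\binom d2-p^2\sum_i\Delta_i$ be the value of $\theta(z)$ at $\varepsilon(s)$. For $s>0$ it is an eigenvalue of $T_0-p^2s^{-1}\mathcal N$, by Corollary~\ref{onshell}(i).

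On class functions this operator is self-adjoint and irreducible, and its off-diagonal entries are non-negative. So its largest eigenvalue is simple for every $s\in(0,\infty]$. As $s\to\infty$, the number $\theta_s$ tends to $\binom d2$, which is the largest eigenvalue of $T_0$. By continuity, $\theta_s$ is the largest eigenvalue for all $s>0$.

Since $\mathcal N\chi=0$, the Rayleigh quotient of $\chi$ for this operator is $\theta$. Thus $\theta_s\ge\theta$ for $s>0$, and therefore $\theta_0\ge\theta$. By Corollary~\ref{onshell}(ii), the Bethe vector at $\varepsilon(0)$ is an eigenvector of $T$ with eigenvalue $\theta_0$. So $\theta_0=\theta$, and this vector is proportional to $\chi$. The first assertion is \eqref{crit} for $s=0$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\varepsilon$ be as in Proposition~\ref{solution}, and put $S=\sum_l\varepsilon_l$. By \eqref{rho}, $S=O(w(\log p)/p)$.

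Summing the equations of Proposition~\ref{solution} gives $\sum_l\varepsilon_l\partial_l(M+L)=w$. By Lemma~\ref{estlem}(ii) and (iii) it follows that
$$M+L\ge\Big(1-\frac2{\log p}\Big)w-O(S).$$

Next we bound $\EE\Psi$. An ordering $I$ in Lemma~\ref{vallem} is determined by the predecessor $j$ of each index $i$, where the first index has predecessor $0$. Its term is the product of the factors $(u_i-u_j-1)^{-1}$. For $j=i-1$ this factor is $-1/\varepsilon_i$. For $j\ne i-1,i$ we have $|u_i-u_j-1|\ge\frac12|i-j-1|$. Therefore
$$|\EE\Psi|\le\prod_{i=1}^w\ \sum_{0\le j\le w,\ j\ne i}\frac1{|u_i-u_j-1|}\le\prod_{i=1}^w\Big(\frac1{\varepsilon_i}+O(\log p)\Big)\le\frac{e^{O(S\log p)}}{\varepsilon_1\cdots\varepsilon_w}.$$
Combining these estimates with \eqref{prod}, we obtain
$$-\log\EE\chi=\log\Big|\frac{\Psi(1)}{\EE\Psi}\Big|\ge w\left(1-\frac2{\log p}-O\Big(\frac{\log^2p}p\Big)\right)\ge w\Big(1-\frac3{\log p}\Big).$$
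Finally, $q(d,p)\le\EE\chi$ by Theorem~\ref{ineq}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
(i) Let $d$ be large and $C\sqrt d\le p\le d/\log d$. Then the exponent in Theorem~\ref{main} has absolute value at least $(1-6/\log d)(\log d-1)\ge\log d-7$. So $q(d,p)=O(1/d)$, and there are $O(d/\log^2d)$ such primes.

(ii) Fix $w\ge1$. By the prime number theorem, the proportion of primes $p\le d$ with $\lfloor d/p\rfloor=w$ tends to $1/(w(w+1))$. For these primes $q(d,p)\le e^{-w}+o(1)$. The limiting proportions add up to $1$, and
$$\sum_{w\ge1}\frac{e^{-w}}{w(w+1)}=1+(e-1)\log(1-e^{-1}).$$

(iii) The number of open subgroups of index $d$ is $d$ times the weighted number of connected tame three-point covers of degree $d$. By \eqref{qeq} it is at most $d\cdot d!\,q(d,p)$.
\end{proof}

\end{document}
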